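# Geometric cycles with coefficients and positive scalar curvature: spin manifolds with abelian fundamental group of odd order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed atoral spin manifold of dimension at least five, with abelian fundamental group of odd order, admits positive scalar curvature if and only if its $\alpha$-invariant vanishes. This was conjectured by Hanke. The proof uses cycles with $\mathbb Z/q$-coefficients and a geometric model, by manifolds with local circle actions, for the spin bordism of a mapping cone. In this model the K3 surface can be treated as a singularity of positive scalar curvature.

## 1. Introduction

The topic of this paper is the existence of metrics of positive scalar curvature (psc) on spin manifolds with finite fundamental group. Rosenberg conjectured that a closed manifold with fundamental group of odd order is psc whenever its universal cover is [Ro1, Conjecture 1.2]. For a spin manifold $M$ of dimension $n\ge5$, this says that $\alpha(M)\in KO_n(pt)$ is the only obstruction.

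Following [Ha2], a class in $H_n(X;\mathbb Z)$ is *$p$-atoral* if every product of $n$ classes in $H^1(X;\mathbb Z/p^\ell)$ vanishes on it, for every $\ell$. A manifold is $p$-atoral if its fundamental class is. For odd $p$ this is automatic when $\pi_1M$ has fewer than $n$ generators. The main result is the following.

**Theorem 1.1.** *Let $M$ be a closed connected spin manifold of dimension $n\ge5$ whose fundamental group is abelian of odd order. Suppose that $M$ is $p$-atoral for each prime $p$ dividing this order. Then $M$ is psc if and only if $\alpha(M)=0$.*

Hanke proved the non-spin counterpart and conjectured this statement [Ha2, Theorem 1.1 and the end of Section 1]. In the spin case it was known for cyclic groups [Ro1, KS, BGS] and for elementary abelian groups [Sz, BR1, BR2, Ha1]. Theorem 1.1 allows arbitrary rank and exponent, in every dimension $n\ge 5$. It follows from a statement about spin bordism.

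**Theorem 1.2.** *Let $p$ be odd, $A$ a finite abelian $p$-group and $n\ge1$. Then $\widetilde\Omega^{spin}_n(BA)$ is generated by classes of psc manifolds and classes of tori $T^n\to BA$. Every element whose homology class is $p$-atoral is represented by a psc manifold.*

Our point of view resembles that of Deeley's work on $K$-homology with coefficients [De1, De2]. There, a theory defined by a mapping cone is modelled by geometric cycles, and the model is controlled through its Bockstein sequence. We use similar models for homology with $\mathbb Z/q$-coefficients, and for the mapping cone of $BA\to BT$, where $T$ is a torus containing $A$. No operator algebras are needed.

For comparison, Hanke's proof in the non-spin case has three steps:

1. Represent homology classes by manifolds with Baas–Sullivan singularities, all of psc type.
2. Show that the atoral classes of smooth manifolds have psc representatives of this kind.
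3. Remove the singularities, using their curvature (compare [Fü]).

In the spin case one of the singularities must be the K3 surface, and the third step fails. We proceed as follows.

1. Show that the class of a smooth manifold is, modulo tori, a sum of lens space cycles (Section 2.1).
2. Lift both these cycles and the homologies between them to manifolds with local circle actions (Sections 2.2 and 2.3).
3. Use the circles to replace K3 by a twisted family of non-spin psc manifolds, keeping the total space spin (Section 2.4).

The first step is a version of [Ha2, Theorem 1.6]. Toda brackets of lens spaces, group homomorphisms and Milnor-type operations are used for this purpose in [BR1, Ha2]; we need a more explicit conclusion and give an independent proof. The local actions are special F-structures in the sense of [CG]. That a spin circle bundle can get psc from a non-spin base is well known (see [BR3, Wi]). The new point is that this can be arranged coherently for many circles at once. Section 3 derives Theorem 1.1 and two extensions.

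### 1.1. Geometric cycles

Until Section 3, $p$ is odd and $A$ is a finite abelian $p$-group. The letter $q$ denotes a power of $p$, and $A[q]=\{g\in A: qg=0\}$. We write $\Omega_*$ for spin bordism localized at $p$. Since $\widetilde\Omega_n(BA)$ is a finite $p$-group and the psc classes form a subgroup, we may always pass to multiples prime to $p$.

Faces of manifolds with corners are collared, and metrics are products near faces. A psc corner can be rounded while keeping psc, by rounding the flat normal factor at a large scale. We use the following standard results.

- **Surgery** [GL, Ga]. Let $W$ be built from a collar on a psc manifold by attaching handles of index at most $\dim W-3$ away from its boundary. Then the metric extends to a psc metric on $W$ which is a product near the new end. Isotopic psc metrics on a closed manifold are concordant.
- **Bordism** (see [Fü, Theorem 1.1]). A closed connected spin manifold of dimension at least five is psc if its spin bordism class over $B\pi_1$ has a psc representative.
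- **Stolz's theorem** [St]. A simply connected closed spin manifold of dimension at least five with $\alpha=0$ is psc.

We have $\Omega_*(pt)=\mathbb Z_{(p)}[y_1,y_2,\dots]$ with $\dim y_i=4i$. Take $y_1=K3$ with a Ricci-flat metric. Since $\hat A(K3)=2$, we can arrange $\hat A(y_i)=0$ for $i\ge2$, and so choose these $y_i$ to be psc.

A *singular manifold* is a spin manifold with Baas–Sullivan singularities $y_1,y_2,\dots$. Thus it has faces $y_i\times N^{(i)}$, compatible at corners, on which maps factor through $N^{(i)}$. The resulting bordism theory $\Omega^s_*$ is $H_*(-;\mathbb Z_{(p)})$ [Ba].

A $\mathbb Z/q$-manifold has as boundary $q$ copies of one manifold, and the Bockstein $\delta_q$ selects one copy [De1]. Singular $\mathbb Z/q$-manifolds represent $H_*(-;\mathbb Z/q)$. The basic examples are those whose Bockstein is a lens space.

**Definition 1.3.** Write $H^*(B\mathbb Z/q;\mathbb Z/q)=\Lambda(x)\otimes\mathbb Z/q[e]$, where $e$ is the Chern class of the standard character. For $g\in A[q]$, let
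$$\gamma_w(g)=\gamma^q_w(g)\in H_{2w}(BA;\mathbb Z/q)$$
be the image of the class dual to $e^w$ under $1\mapsto g$. Put $L_w(g)=\delta_q\gamma_w(g)\in H_{2w-1}(BA)$. For $h\in A$, let $\sigma(h)\in H_1(BA)$ be the corresponding class.

Up to sign, $L_1(g)=\sigma(g)$, and $L_w(g)$ reduces mod $q$ to the Pontryagin product $\sigma(g)\gamma_{w-1}(g)$. Dualizing the diagonal and the addition of $\mathbb Z/q$ gives
$$\gamma_w(g+g')=\sum_{i+j=w}\gamma_i(g)\gamma_j(g'),\qquad \gamma_i(g)\gamma_j(g)=\tbinom{i+j}{i}\gamma_{i+j}(g),\qquad \gamma_w(kg)=k^w\gamma_w(g).\tag{1}$$

Let $\rho:\mathbb Z/pq\to\mathbb Z/q$ be the projection and $\iota:\mathbb Z/q\to\mathbb Z/pq$ the inclusion. As maps of groups, they pull $e$ back to $pe$ and $e$ respectively. Hence, with $\rho_*$ and $\iota_*$ denoting change of coefficients,
$$\rho_*\gamma_w^{pq}(g)=\gamma^q_w(pg)\quad(g\in A[pq]),\qquad \gamma_w^{pq}(g)=p^{w-1}\iota_*\gamma^q_w(g)\quad(g\in A[q],\ w\ge1).\tag{2}$$
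Also $\delta_{pq}\iota_*=\delta_q$ and $\iota_*(a)\,b=\iota_*(a\,\rho_*b)$.

**Definition 1.4.** Let $H^+_*\subset H_*(BA)$ be the subgroup generated, for all $q$, by

1. the products $L_w(g)\,y$ with $w\ge2$ and $y\in H_*(BA)$;
2. the classes $\delta_q\big(\gamma_{w_1}(g_1)\cdots\gamma_{w_k}(g_k)\big)\,\sigma(h_1)\cdots\sigma(h_s)$ with $k\ge1$, $s\ge 0$ and all $w_j\ge2$.

Let $\mathcal T_n$ be the subgroup generated by the toral classes $\sigma(h_1)\cdots\sigma(h_n)$. Both subgroups are natural in $A$.

## 2. Main Results

### 2.1. The homology classes of smooth manifolds

**Proposition 2.1.** *For $n\ge1$, the class of a closed oriented manifold $M^n\to BA$ lies in $H_n^++\mathcal T_n$.*

Fix a homomorphism $u:H_n(BA)\to\mathbb Q/\mathbb Z$ vanishing on $H^+_n+\mathcal T_n$, and put $u_q=u\circ\delta_q$. We must show that $u[M]=0$. Call $w$ the *weight* of $\gamma_w(g)$.

**Lemma 2.2.** *The map $u_q$ vanishes on all Pontryagin multiples of the classes $L_w(g)$, $w\ge 2$. It also vanishes on every monomial in the $\gamma$'s and $\sigma$'s which is not of the form*
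$$\gamma_1(g_0)\gamma_{w_1}(g_1)\cdots\gamma_{w_k}(g_k)\,\sigma(h_1)\cdots\sigma(h_s),\qquad k\ge1,\quad w_j\ge2 .$$
*For fixed weights, denote its value on this monomial by $\Phi_q(g_0,\dots,g_k;h_1,\dots,h_s)$. Then:*

(a) *$\Phi_q$ is additive in each argument, $p\Phi_q=0$, and $\Phi_q$ changes sign when any two arguments lying in $A[q]$ are exchanged.*

(b) *$\Phi_q=0$ unless the $w_j$ are distinct powers of $p$.*

(c) *$\Phi_q=0$ if some $g_j$ lies in $pA$ and some $h_i$ lies in $A[q]$.*

(d) *$\Phi_q=0$ if all the $g_j$, with at most one exception, lie in $pA$.*

*Proof.* The Bockstein commutes up to sign with multiplication by integral classes. This gives the first claim. It also shows that $u_q$ kills monomials having no weight equal to one, and those of the form $\gamma_1(g)\sigma(h_1)\cdots\sigma(h_s)$. By (1),
$$\gamma_1(g_1)\cdots\gamma_1(g_m)=\sum_{S\subset\{1,\dots,m\}}(-1)^{m-|S|}\gamma_m\Big(\sum_{j\in S}g_j\Big).$$
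So monomials with two or more weights equal to one are killed as well.

(a) Replace $\gamma_1(g_0)\gamma_{w_j}(g_j)$ in the monomial by $\gamma_{w_j+1}(g_0+g_j)$. The result is killed by $u_q$. Expand it by (1). Only the two terms with a factor of weight one survive, so $\Phi_q$ is antisymmetric in $g_0,g_j$. Hence it is antisymmetric in all the $g$'s. It is additive in $g_0$, and therefore in each $g_j$. Replacing $g_1$ by $pg_1$ gives $p\Phi_q=p^{w_1}\Phi_q$, so $p\Phi_q=0$.

Clearly $\Phi_q$ is additive and alternating in the $h$'s. It vanishes when $g_0=h_1$, because $\sigma(g_0)\gamma_1(g_0)$ is, up to sign, the reduction of $L_2(g_0)$. Polarizing gives the remaining antisymmetry.

(b) If two weights agree, $\Phi_q$ is both symmetric and antisymmetric in the corresponding arguments, so it vanishes. Now let $0<i<w_j$. By (1), $\binom{w_j}{i}\Phi_q$ is the value of $u_q$ on a monomial containing $\gamma_i(g_j)\gamma_{w_j-i}(g_j)$. This monomial has either two weights equal to one or a repeated argument, so the value is zero. Unless $w_j$ is a power of $p$, one of these binomial coefficients is prime to $p$.

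(c) Exchange $g_j$ and $h_i$ and use (a).

(d) We may assume $g_j=pg'_j$ for $j\ge1$; then $g'_j\in A[pq]$. Suppressing the $h$'s, (2) and (a) give
$$\Phi_q(g_0,pg_1',pg_2',\dots)=\Phi_{pq}(g_0,g_1',g_2',\dots)=-\Phi_{pq}(g_1',g_0,g_2',\dots)=-p^{w_1-1}\Phi_q(pg_1',g_0,pg_2',\dots)=0.\qquad\square$$

Write $A=\prod_i\mathbb Z/q_i$, with generators $a_i$, and now let $q=\min q_i$. Call $i$ *low* if $q_i=q$ and *high* otherwise. We have $H^*(BA;\mathbb F_p)=\Lambda(x_i)\otimes\mathbb F_p[e_i]$.

For $j\ge0$, let $Q_j$ be the odd derivation sending $x_i$ to $e_i^{p^j}$ for low $i$, and all other generators to zero. The $Q_j$ anticommute. Every class lifts to $\mathbb Z/q$-cohomology, and $Q_0$ is the reduction of the integral Bockstein of such a lift. In particular, $Q_0y$ always lifts to an integral torsion class.

**Lemma 2.3.** *If $M\to BA$ is a closed oriented manifold and $j\ge1$, then $\langle Q_jy,[M]\rangle=0$ for all $y$.*

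*Proof.* Let $P$ be the Milnor basis element of the Steenrod algebra dual to $\xi_j$. It acts as a derivation, with $Px_i=0$ and $Pe_i=e_i^{p^j}$. Thus $Q_j=PQ_0-Q_0P$.

On the Thom class of the stable normal bundle of $M$, the operation $P$ is multiplication by the reduction of an integral polynomial $s$ in the Pontryagin classes. The top class of the Thom space is spherical, so $\langle Pv,[M]\rangle=-\langle sv,[M]\rangle$ for all $v$. Hence
$$\langle Q_jy,[M]\rangle=-\langle sQ_0y+Q_0Py,[M]\rangle .$$
The class on the right lifts to an integral torsion class, so the pairing vanishes. $\square$

*Proof of Proposition 2.1.* We use induction on $|A|$. Let $\pi$ be the projection of $A$ onto the product of the high factors. By induction $u(\pi_*[M])=0$, so it suffices to treat $z=[M]-\pi_*[M]$. This class lies in the homology of the summand
$$\widetilde C_*(BA_{low})\otimes C_*(BA_{high}),$$
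which is killed by $q$. Hence $z=\delta_qm$, where $m$ is a mod $q$ class in the same summand.

The module $H_*(BA;\mathbb Z/q)$ has a basis of products with one factor for each $i$. That factor is $1$, or $\gamma_w((q_i/q)a_i)$, or $\sigma(a_i)$, or the reduction of a lens space class of $\mathbb Z/q_i$ of dimension at least three. By Lemma 2.2, $u_q=\frac1p\langle f,-\rangle$ for some $f\in H^{n+1}(BA;\mathbb F_p)$. Discard the terms of $f$ containing no low variable, since they vanish on $m$.

By the first assertions of Lemma 2.2, together with (a) and (b), $f$ is a linear combination of terms
$$\mu\cdot Q_K(x_I),\qquad Q_K=\prod_{j\in K}Q_j,\quad x_I=\prod_{i\in I}x_i .$$
Here $\mu$ is a monomial in the high variables, $I$ is a nonempty set of low indices, and $K\subset\{0,1,2,\dots\}$. Indeed, $Q_K(x_I)$ is the alternating sum over all ways of assigning the weights $p^j$, $j\in K$, to distinct indices in $I$, with the remaining indices contributing $x_i$.

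Suppose first that $\mu$ contains no $e_i$. Then all $\gamma$-factors are low, so $0\in K$ and $|K|\ge2$. The term lies in the image of $Q_0Q_j$ for some $j\ge1$.

Suppose next that $\mu$ contains some $e_i$. Since $(q_i/q)a_i\in pA$, part (c) gives $|K|=|I|$, and part (d) gives $|I|\ge2$. Now $Q_K(x_I)=\pm\det(e_i^{p^j})_{i\in I,j\in K}$ is divisible by every nonzero $\mathbb F_p$-linear form in the $e_i$, $i\in I$. It is therefore divisible by the Moore determinant $Q_0Q_1\cdots Q_{|I|-1}(x_I)$, which is the product of these forms, taken up to scalars. The $Q_j$ are $\mathbb F_p[e]$-linear, so the term lies in the image of $Q_0Q_1$.

Thus $f=\sum_{j\ge1}Q_0Q_jv_j$ for some classes $v_j$. By Lemma 2.3,
$$\langle f,m\rangle=\sum_j\pm\langle Q_jv_j,z\rangle=0 .\qquad\square$$

### 2.2. A geometric model for the mapping cone

Fix a finite set $\Lambda$ and generators $(g_\lambda)_{\lambda\in\Lambda}$ of $A$, with repetitions allowed. Below, $I$ and $J$ are nonempty subsets of $\Lambda$. Let $T^I=\mathbb R^I/\mathbb Z^I$, and let $\Delta^I$ be the simplex with vertex set $I$. A circle action on a spin manifold has *odd type* if it does not lift to the spin structure over any component.

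**Definition 2.4.** An $n$-dimensional *F-manifold* $M$ is a collection of compact spin manifolds with corners $M_I$, of dimension $n+1-|I|$. The faces of $M_I$ are the $M_{I\cup\lambda}$, $\lambda\notin I$. Each $M_I$ has a principal $A$-bundle and a free $T^I$-action, compatible with faces and collars. The $\lambda$-th circle acts with odd type and has holonomy $g_\lambda$ along its orbits. The *realization* of $M$ is the closed spin manifold
$$|M|=\bigcup_IM_I\times\Delta^I\longrightarrow BA .$$
F-manifolds with boundary, and singular F-manifolds, are defined by allowing further faces. On a singular face $y_i\times M^{(i)}_I$, the bundle and the action come from $M_I^{(i)}$. We denote the $p$-local bordism groups by $F_n$ and, with singularities, by $F^s_n$.

Put $T=\mathbb R^\Lambda/\ker(\mathbb Z^\Lambda\to A)$. This torus contains $A$, and $T/A=T^\Lambda$. The following sequence takes the place of the Bockstein sequence.

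**Lemma 2.5.** *There is an isomorphism $F_n\cong\Omega_{n+1}(BT,BA)$, and hence an exact sequence*
$$\Omega_{n+1}(BT)\to F_n\xrightarrow{\ |\cdot|\ }\Omega_n(BA)\to\Omega_n(BT).$$
*The same holds, compatibly, for $F^s_n$ and $\Omega^s_*$.*

*Proof.* A $T$-bundle determines line bundles $N_\lambda$, $\lambda\in\Lambda$. A reduction to $A$ is a trivialization of all of them. Given $(V,\partial V)\to(BT,BA)$, extend the trivializations to sections whose zero sets $D_\lambda$ meet transversally. Choose compatible tubular neighbourhoods of the intersections $D_I$, starting with the deepest, and let $U$ be their union.

Let $M_I$ be the torus bundle of $(N_\lambda)_{\lambda\in I}$ over the part of $D_I$ outside the neighbourhoods of deeper intersections. Away from their zeros, the sections define an $A$-bundle with holonomy $g_\lambda$ around $D_\lambda$. The circles act with odd type because the spin structure extends over the normal discs. So $M$ is an F-manifold with $|M|=\partial U$, and the complement of $U$ is a bordism over $BA$ from $\partial V$ to $|M|$.

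Conversely, given $M$, glue $U$ together from the pieces $M_I\times_{T^I}(D^2)^I$. The spin structure extends because the actions have odd type. The action of $T^I$ lifts to an action of $\mathbb R^I$ on the $A$-bundle $\widetilde M_I$. Combined with translation through $\mathbb R^I\to T$, this gives an action of $T^I$ on $\widetilde M_I\times_AT$. That $T$-bundle therefore descends to $M_I/T^I$ and extends over $U$.

Both constructions apply to bordisms and to singular manifolds, provided choices are made on the deepest strata first. They are mutually inverse, since $V$ and $U$ are bordant in $(BT,BA)$. $\square$

**Definition 2.6.** An *adapted metric* consists of compatible metrics on the $M_I$ of the form
$$g_{M_I/T^I}+\sum_{\lambda\in I}\ell_\lambda^2\,\theta_\lambda^2 .$$
Here the $\theta=(\theta_\lambda)$ are compatible connections and the $\ell_\lambda>0$ are constants independent of $I$. On a singular face we require the product of a constant multiple of the metric of $y_i$ with an adapted metric on $M^{(i)}$. The metric is *positive* if every $M_I$ is psc.

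By downward induction over the strata, adapted metrics exist and extend from the boundary. Fix compatible metrics on the simplices. If $g$ is positive, then $t^2g$ makes $|M|$ psc for all small $t$.

**Lemma 2.7.** *Let $\varepsilon>0$ and $0<r\le1$. Any $\ell_\lambda$, or the scale of any $y_i$, can be multiplied by $r$ through a path of adapted metrics. Along the path, the minimum of the scalar curvature on each $M_I$, and on its boundary, drops by at most $\varepsilon$.*

*Proof.* The scalar curvature of $M_I$ is
$$\mathrm{scal}(M_I/T^I)-\tfrac14\sum_{\lambda\in I}\ell_\lambda^2|d\theta_\lambda|^2 .$$
So if $\lambda\in I$, it does not decrease when $\ell_\lambda$ decreases. If $\lambda\notin I$, attach to $M_I$ a collar $M_{I\cup\lambda}\times[0,R]$ along which $\ell_\lambda$ passes slowly from its old value to its new one. For large $R$ this costs at most $\varepsilon$. These collars are compatible with faces. To get the path, first lengthen the collars and then vary $r$.

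For $y_i$, use collars on the $i$-th singular face and the inequality $\mathrm{scal}(y_i)\ge0$. $\square$

### 2.3. Lens space cycles

**Proposition 2.8.** *For a suitable $\Lambda$, any given class in $H_n^+$ is represented by the realization of a closed singular F-manifold with a positive adapted metric.*

*Proof.* We treat the generators in Definition 1.4, using new elements of $\Lambda$ for each summand.

For $w\ge2$, let $L$ be the circle bundle over $\mathbb{CP}^{w-1}$ of degree $q$ if $w$ is odd, and of degree $2q$ if $w$ is even. Its disc bundle is spin, so $L$ has a spin structure for which the circle action has odd type. A connection metric with short fibres is psc. The surjection $\pi_1L\to\mathbb Z/q$ sends $[L]$ to a generator of $H_{2w-1}(B\mathbb Z/q)$.

For a generator of the first kind, take $L\times Q$, where $Q$ is a singular manifold representing $y$, and make $L$ small.

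For the second kind we may omit the $\sigma$'s, since we can multiply by a torus at the end. Let $S_j$ be the $2w_j$-skeleton of $B\mathbb Z/q$, and let $L_j\to S_j$ be the lens space of dimension $2w_j-1$ just chosen. Put $t_j=2w_1+\dots+2w_j$. Our generator is the image of a class in $H_{t_k-1}(S_1\times\dots\times S_k)$.

Let $E^j_*(Y)$ be the bordism theory of singular manifolds over $S_1\times\dots\times S_j\times Y$ with the additional singularities $L_1,\dots,L_j$. On a face $L_i\times Q'$, we require the $S_i$-coordinate to be the given map on $L_i$, and the other coordinates to factor through $Q'$. This is a homology theory in $Y$, with $E^0_*=\Omega^s_*$. Passing to the last singular stratum gives the usual Bockstein sequence
$$E^{j-1}_{d-2w_j+1}(pt)\xrightarrow{\times L_j}E^{j-1}_d(S_j)\to E^j_d(pt)\to E^{j-1}_{d-2w_j}(pt)\xrightarrow{\times L_j}E^{j-1}_{d-1}(S_j).$$

We claim that $E^j_d(pt)$ is $\mathbb Z_{(p)}$ for $d=t_j$, and is zero for $d>t_j$ and for $d=t_j-1$. This is clear for $j=0$. Assume it for $j-1$. We have $H_{2w_j}(S_j)=0$ and $H_{2w_j-1}(S_j)=\mathbb Z/q$. So the Atiyah–Hirzebruch spectral sequence shows that $E_d^{j-1}(S_j)$ vanishes for $d\ge t_j$. For $d=t_j-1$ it is $\mathbb Z/q$, generated by $L_j$ times a generator of $E^{j-1}_{t_{j-1}}(pt)$. The exact sequence now proves the claim.

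In particular our class vanishes in $E^k_{t_k-1}(pt)$. Let $Q$ be a null-bordism, with lens strata $Q_I$ for $I\subset\{1,\dots,k\}$. The union of its lens faces represents the class up to sign. This union is the realization of the singular F-manifold
$$N_I=\prod_{j\in I}L_j\times Q_I ,$$
where the $j$-th circle acts on $L_j$.

Choose metrics on the $Q_I$ which are products on all faces. Then shrink $L_1,\dots,L_k$ in turn, using collars as in Lemma 2.7. The $j$-th step makes $N_I$ psc whenever $j\in I$, and preserves the positivity already obtained. $\square$

### 2.4. The K3 singularity

**Definition 2.9.** A *family* $X$ is a collection of compact oriented manifolds with corners $X_I$, of dimension $3+|I|$, whose faces are the $X_{I\setminus\lambda}$ (there are none if $|I|=1$). A *twisting* of $X$ consists of

- line bundles $\xi_\lambda$ on $X_I$ for $\lambda\in I$, compatible with faces and trivialized on $X_J$ when $\lambda\notin J$;
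- compatible spin structures on $TX_I\oplus\bigoplus_{\lambda\in I}\xi_\lambda$.

Bordisms of families and of twisted families are defined in the same way, one dimension higher.

For example, $K3\times\Delta=(K3\times\Delta^I)_I$ is twisted by trivial line bundles.

**Lemma 2.10.** *The twisted family $K3\times\Delta$ is bordant to a twisted family $X$ whose members carry compatible psc metrics.*

*Proof.* We use the following move. Let $C$ be a bordism, relative to the boundary, starting at $X_I$. For each $J\supset I$, attach $C\times[0,1]^{J\setminus I}$ to the top of $X_J\times[0,1]$ along the collar of $X_I$. The result is a bordism of families, twisted if $C$ is. It replaces $X_I$ by the other end of $C$, and changes only the $X_J$ with $J\supset I$. The members of a bordism of families can be modified in the same way.

Let $E$ be the disjoint union of two copies of $\mathbb{CP}^2\#9\overline{\mathbb{CP}^2}$, and let $\xi$ be its anticanonical bundle. Then $E$ is psc, $TE\oplus\xi$ is spin, $c_1(\xi)^2=0$, and the signature is $-16$. The group $\Omega_4^{spin^c}$ is detected by the signature and $c_1^2$. So there is a $\mathrm{spin}^c$ bordism $C_0$ from $(E,\xi)$ to K3 with the trivial bundle.

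Start with $X=K3\times\Delta$ and the oriented bordism of families $W=C_0\times\Delta$ from $E\times\Delta$ to $X$. Make $E$ so small that every $E\times\Delta^I$ is psc. We change $X$ by twisted moves, each of which is also appended to $W$, and we change $W$ by oriented moves. By induction on $|I|$, we construct compatible psc metrics on $W_I$ and $X_I$.

If $I=\{\lambda\}$, use $C_0$ to replace $X_I$ by $(E,\xi)$. Then $W_I$ is $C_0\cup_{K3}-C_0$. This is bordant relative to its boundary to $E\times[0,1]$, so we replace it by that psc cylinder.

Let $|I|\ge2$, so that $d=\dim X_I\ge5$. By twisted surgeries in the interior, make $X_I$ connected and simply connected. Then take the connected sum with the nontrivial $S^{d-2}$-bundle over $S^2$, on which one $\xi_\lambda$ is the pullback of the Hopf bundle. This manifold bounds its disc bundle in the twisted sense. Now $X_I$ is non-spin.

By oriented surgeries in the interior of $W_I$, make it connected and simply connected, with $w_2:\pi_2W_I\to\mathbb Z/2$ an isomorphism. Then the pair $(W_I,X_I)$ is $2$-connected. Since $\dim W_I\ge6$, handle cancellation shows that $W_I$ is built from
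$$(E\times\Delta^I)\cup\bigcup_{J\subsetneq I}W_J$$
by attaching handles of index at most $\dim W_I-3$. A neighbourhood of this part of the boundary is already psc. After rounding its inner corners, the surgery theorem extends the metric over $W_I$, and hence over $X_I$. $\square$

**Proposition 2.11.** *Let $Y$ be an F-manifold with boundary $Z$, and let $h$ be a positive adapted metric on $Z$. For small $t$, give $K3\times|Z|$ the psc metric defined by $t^2h$ and any multiple of the Ricci-flat metric. Then $K3\times|Y|$ is spin bordant over $BA$, relative to its boundary, to a manifold over which this psc metric extends.*

*Proof.* Let $X$ be a twisted family and $M$ an F-manifold. Let $P_I\to X_I$ be the torus bundle of $(\xi_\lambda)_{\lambda\in I}$. Let $T^I$ act on $M_I$ through the power map $z\mapsto z^{|A|}$, and define
$$X\otimes M=\bigcup_IP_I\times_{T^I}M_I .$$
For $J\subset I$, the pieces indexed by $J$ and $I$ are glued along $P_J\times_{T^J}M_I$. Around this stratum there are $2^{|I\setminus J|}$ pieces, each contributing an orthant. So the union is smooth, and metrics that are products near the faces glue smoothly.

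The power of the action lifts to the $A$-bundle, so $X\otimes M$ maps to $BA$. Since $|A|$ is odd, each circle still acts with odd type. The action therefore lifts to the spin structure of $TM_I\oplus\mathbb C^I$. Hence the sum of the vertical tangent bundle with $\bigoplus\xi_\lambda$ is spin. So is $TX_I\oplus\bigoplus\xi_\lambda$, and each $\xi_\lambda\oplus\xi_\lambda$ is canonically spin. This gives a spin structure on $X\otimes M$. Note that $(K3\times\Delta)\otimes M=K3\times|M|$.

Choose compatible metrics on $X$, compatible connections on the $\xi_\lambda$, and an adapted metric on $M$. Each piece is then a Riemannian submersion over $X_I$ with totally geodesic fibres. O'Neill's formula gives
$$\mathrm{scal}(X\otimes M)\ge\mathrm{scal}(X_I)+\mathrm{scal}(M_I)-c\max_\lambda\ell_\lambda^2,\tag{3}$$
where $c$ depends only on $A$ and the data on $X$. The construction and the estimate also apply to bordisms of twisted families.

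Now let $B$ be the bordism from $K3\times\Delta$ to $X$ given by Lemma 2.10. Then $B\otimes Y$ is a bordism, relative to the boundary, from $K3\times|Y|$ to
$$(B\otimes Z)\cup(X\otimes Y).$$
Extend the metrics on the two ends of $B$ over $B$. By (3), $t^2h$ makes $B\otimes Z$ psc for small $t$. Changing the scale of K3 is a psc isotopy on $K3\times|Z|$, so that scale is immaterial.

Since $X$ is psc, (3) also gives an $\eta>0$ such that $X\otimes M$ is psc whenever
$$\mathrm{scal}(M_I)\ge-\eta\quad\text{and}\quad\ell_\lambda\le\eta\qquad\text{for all }I,\lambda.\tag{4}$$
Extend $h$ to an adapted metric $g$ on $Y$. Use Lemma 2.7 to multiply all the $\ell_\lambda$ by $r$. This gives metrics $g_r$ whose scalar curvature is bounded below independently of $r$, and whose restrictions $h_r$ to $Z$ are positive. Choose first $R$ large and then $r$ small, so that $R^2g_r$ satisfies (4). Then $X\otimes Y$ is psc.

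It remains to match the two metrics on $X\otimes Z$. Join $t^2h$ to $t^2h_r$ by the path of Lemma 2.7, and then to $R^2h_r$ by scaling. For small $t$, every metric on this path is positive and satisfies (4). The two metrics on $X\otimes Z$ are therefore isotopic, and we insert a psc concordance between them. $\square$

### 2.5. Removing the singularities

**Theorem 2.12.** *If the homology class of $z\in\widetilde\Omega_n(BA)$ lies in $H_n^+$, then $z$ is represented by a psc manifold.*

*Proof.* Choose $\Lambda$ and a positive singular F-manifold $N$ representing the homology class of $z$, as in Proposition 2.8. The group $\Omega_n(BT)$ is torsion-free, so $z$ maps to zero in it. By Lemma 2.5, $z=[|M|]$ for a nonsingular F-manifold $M$.

The difference $[M]-[N]\in F^s_n$ has trivial realization, so it comes from $\Omega^s_{n+1}(BT)$. The map $\Omega_{n+1}(BT)\to\Omega^s_{n+1}(BT)$ is onto, since the Atiyah–Hirzebruch spectral sequence is concentrated in even degrees. We may therefore alter $M$, without changing $z$, so that there is a singular F-bordism from $M$ to $N$.

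Let $y_i\times Y^{(i)}$, for $1\le i\le m$, be the singular faces of this bordism. Then $\partial Y^{(i)}=N^{(i)}$. Suppose $m\ge2$. Extend the adapted metric of $N^{(m)}$ over $Y^{(m)}$. Since $y_m$ is psc, $y_m\times Y^{(m)}$ is positive once $y_m$ is small enough. By Lemma 2.7 we can make $y_m$ equally small in $N$ while keeping $N$ positive.

Then $N\cup(y_m\times Y^{(m)})$ is a positive singular F-manifold. After straightening the corner, it is bordant to $M$ using only the singularities $y_1,\dots,y_{m-1}$. Repeating this, we may assume $m=1$.

Put $Y=Y^{(1)}$ and $Z=\partial Y$. Then $z$ is represented by
$$|N|\cup_{K3\times|Z|}(K3\times|Y|).$$
As K3 is scalar-flat, the metric on $Z$ is positive. Scale $N$ down so that $|N|$ is psc, and apply Proposition 2.11 to $K3\times|Y|$. $\square$

*Proof of Theorem 1.2.* Let $z\in\widetilde\Omega_n(BA)$. By Proposition 2.1, its homology class is $h^++\tau$ with $h^+\in H_n^+$ and $\tau\in\mathcal T_n$. Represent $\tau$ by tori with bounding spin structures, and subtract them from $z$. Theorem 2.12 applies to the difference. This proves the first assertion.

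For the second, note that $H^1(B\mathbb Z/q;\mathbb Z/p^\ell)$ is cyclic and $p$ is odd, so the product of any two of its elements vanishes. Hence products of degree one classes vanish on $L_w(g)\,y$ for $w\ge2$. They also vanish in degrees above $k+s$ on $(B\mathbb Z/q)^k\times T^s$, whereas a generator of the second kind has degree at least $4k-1+s$. So every class in $H^+_n$ is $p$-atoral.

If $z$ is $p$-atoral, it follows that $\tau$ is too. Write $\tau=\sum_{|I|=n}c_I\prod_{i\in I}\sigma(a_i)$. The $I$-th product has order dividing $q_I=\min_{i\in I}q_i$. Evaluating the product of the coordinate classes indexed by $I$, with coefficients $\mathbb Z/q_I$, gives $c_I\equiv0\pmod{q_I}$. Thus $\tau=0$, and Theorem 2.12 applies to $z$. $\square$

## 3. Connection with the Gromov–Lawson–Rosenberg Conjecture

*Proof of Theorem 1.1.* It is classical that $\alpha$ vanishes on psc spin manifolds. For the converse, let $A=\pi_1M$, with Sylow subgroups $A_p$. Integrally,
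$$\Omega_n^{spin}(BA)=\Omega_n^{spin}\oplus\bigoplus_p\widetilde\Omega_n^{spin}(BA_p).$$
The first component of $[M]$ has $\alpha=0$, so it has a psc representative by Stolz's theorem. The component at $p$ is $p$-atoral, so it has a psc representative by Theorem 1.2. The bordism theorem now shows that $M$ is psc. $\square$

In particular, Rosenberg's conjecture holds for spin manifolds of dimension $n\ge5$ whose fundamental group is abelian of odd order and has rank less than $n$. For rank at most four there is no restriction beyond $n\ge5$.

The Gromov–Lawson–Rosenberg conjecture asserts that a closed connected spin manifold of dimension at least five is psc if and only if its index in $KO_n(C^*_r\pi_1M)$ vanishes. Vanishing is necessary by [Ro2].

**Corollary 3.1.** *Let $M$ be a closed connected spin manifold of dimension $n\ge5$ with $\pi_1M=\mathbb Z^r\times A$, where $A$ is abelian of odd order. If $M$ is $p$-atoral for all $p$ dividing $|A|$, then the conjecture holds for $M$.*

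*Proof.* Products with the coordinate subtori $T^J$, given bounding spin structures, yield a splitting
$$\Omega^{spin}_n(T^r\times BA)=\bigoplus_{J\subset\{1,\dots,r\}}\Omega^{spin}_{n-|J|}(BA).$$
Suppose the index vanishes. Then so does its image in $KO_n(C_r^*\mathbb Z^r)\cong KO_n(T^r)$, and hence each component of $[M]$ has $\alpha=0$. The part of such a component coming from a point has a psc representative in dimensions at least five. It is zero in lower dimensions, where $\alpha$ is injective.

The reduced part at $p$ is $p$-atoral, as one sees by multiplying with the coordinate classes of $T^J$. Theorem 1.2 therefore applies to it. Products of psc manifolds with tori are psc, and the bordism theorem finishes the proof. $\square$

Atorality cannot be omitted from Corollary 3.1, as Schick's example with group $\mathbb Z^4\times\mathbb Z/3$ shows [Sc].

**Corollary 3.2.** *Let $M$ be a closed connected spin manifold of dimension $n\ge5$ with finite fundamental group. Let $M_p$ be the cover corresponding to a Sylow $p$-subgroup. Suppose that for each odd $p$ this subgroup is abelian and $M_p$ is $p$-atoral. Then $M$ is psc if and only if $M_2$ is.*

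*Proof.* By Kwasik and Schultz [KS], $M$ is psc if and only if every $M_p$ is. Suppose that $M_2$ is psc. Then the universal cover $\widetilde M$ is psc, so $\alpha(\widetilde M)=0$.

For odd $p$, the class $[\widetilde M]-|\pi_1M_p|\,[M_p]\in\Omega_n^{spin}$ is the transfer of a reduced class. It is thus $p$-torsion, and hence zero. Since $KO_n(pt)$ has no odd torsion, $\alpha(M_p)=0$. Now apply Theorem 1.1. $\square$

We make no claim about the tori themselves. For an abelian group $A$ of odd order and $n\ge5$, Theorem 1.2 reduces Rosenberg's conjecture for spin $n$-manifolds to a single question: does every map $T^n\to BA$, with a bounding spin structure on $T^n$, have a psc representative in its bordism class? Our method also says nothing at the prime $2$, since Proposition 2.11 twists by an odd power of the circle actions.
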